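\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Jc}{J_{\mathrm{cyl}}}

\begin{document}

\title{The nearby Lagrangian conjecture for flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arnold's nearby Lagrangian conjecture predicts that a closed exact Lagrangian in a cotangent bundle is Hamiltonian isotopic to the zero section. Its strong form predicts that the space of all such Lagrangians is contractible. We prove the conjecture for the Klein bottle, and the strong form for both the Klein bottle and the torus. The proof adapts the analysis of pseudoholomorphic curves in the mapping torus of a Dehn twist, due to Hutchings and Sullivan, to the neighborhood of a Lagrangian torus.
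\end{abstract}

\section{Introduction}

Let $Q$ be a closed connected manifold, and let $\lambda=p\,dq$ be the canonical $1$-form on $T^*Q$. A Lagrangian $L\subset T^*Q$ is \emph{exact} if $\lambda|_L$ is exact. Let $\LL(Q)$ be the space of closed connected exact Lagrangians in $T^*Q$, with the $C^\infty$ topology. Smooth paths in $\LL(Q)$ are generated by compactly supported Hamiltonians, so the \emph{nearby Lagrangian conjecture} says that $\LL(Q)$ is connected. The \emph{strong} conjecture says that $\LL(Q)$ is weakly contractible.

Abouzaid \cite{ab} and Kragh \cite{kr} showed that every $L\in\LL(Q)$ projects to $Q$ by a homotopy equivalence. Connectedness is known for the circle, for $S^2$ by Hind \cite{hi}, for $\R P^2$ (see \cite{lw,hpw}), and for the torus by Dimitroglou Rizell, Goodman and Ivrii \cite{dgi}. An analogue for Lagrangian pinwheels is proved in \cite{abh}. The strong form is known for the circle and for $S^2$ \cite{hpw}. On the other hand, a counterexample in high dimensions has recently been announced \cite{oa}.

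\paragraph{Results}
Let $T=\R^2/\Z^2$. Let $K$ be the Klein bottle, the quotient of $T$ by $(q_1,q_2)\mapsto(-q_1,q_2+\frac12)$.

\begin{theorem}\label{thm:klein}
Every closed connected exact Lagrangian in $T^*K$ is Hamiltonian isotopic to the zero section.
\end{theorem}

\begin{theorem}\label{thm:strong}
The spaces $\LL(T)$ and $\LL(K)$ are weakly contractible.
\end{theorem}

For Klein bottles the exactness hypothesis can be dropped.

\begin{corollary}\label{cor:all}
Every Lagrangian Klein bottle in $T^*K$ is Hamiltonian isotopic to the graph of $c\,dq_2$ for a unique $c\in\R$.
\end{corollary}

All three statements are deduced in Section~\ref{sec:consequences} from an equivariant one. Let $G$ be a finite group of isometries of $T$ of the form
\begin{equation}\label{eqn:G}
(q_1,q_2)\longmapsto(\pm q_1+c_1,\ \pm q_2+c_2).
\end{equation}
It acts on $T^*T$ by cotangent lifts. Let $\LL^G\subset\LL(T)$ be the subspace of $G$-invariant Lagrangians.

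\begin{theorem}\label{thm:main}
The space $\LL^G$ is weakly contractible.
\end{theorem}

\paragraph{Motivation}
Among closed surfaces of nonnegative Euler characteristic, the Klein bottle is, to our knowledge, the only one for which the conjecture was open. The higher homotopy groups of $\LL(T)$ also appear not to have been known.

Both questions ask for the same improvement of \cite{dgi}. Their theorem unknots the preimage in $T^*T$ of a Lagrangian in $T^*K$, but the isotopy need not descend to $T^*K$. Nor does their theorem say how the isotopy varies with the Lagrangian. We construct an isotopy which respects symmetries and depends smoothly on parameters.

\paragraph{Remarks on the proofs}
The Reeb flow on the unit cotangent bundle of $T$ is linear on each member of a circle of invariant tori, with a slope that turns monotonically. Locally it is the flow on the mapping torus of a Dehn twist, whose holomorphic curves were studied by Hutchings and Sullivan \cite{hs}. We use two of their ideas.

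The first is that the relative self-intersection number of a surface is twice the area of a lattice polygon assembled from its ends \cite[\S3.2]{hs}. We compactify a codisc bundle of $T$ to $S^2\times S^2$ and consider holomorphic planes of minimal area in the complement of $L$. Here the polygon is the unit square. Its area accounts for all available intersections, and so the planes are embedded and disjoint (Section~\ref{sec:intersection}).

The second is their local energy inequality \cite[\S3.4]{hs}, which restricts the homology class of the slice of a holomorphic curve by an invariant torus. We use it to show that each relevant Reeb orbit bounds exactly one plane, for every almost complex structure (Section~\ref{sec:unique}). Uniqueness is what gives equivariance and smooth dependence on parameters.

The planes then make $L$ a product of two circles in the coordinates given by Gromov's two rulings. A linear interpolation of symplectic forms finishes the proof (Section~\ref{sec:proof}).

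\paragraph{Related work}
Circles of holomorphic planes asymptotic to a Lagrangian torus, and the straightening of their ends, are basic tools in \cite{dgi}. Similar foliations appear in Wendl's work on fillings of $T^3$ \cite{we2}. Coordinates from two rulings go back to Gromov \cite{gro}. Cieliebak and Schwingenheuer \cite{cs} unknot certain monotone tori in $S^2\times S^2$ by means of a compatible sphere fibration. Our arguments do not treat surfaces of negative Euler characteristic; see Section~\ref{sec:general}.

\section{Review of holomorphic curves near a Lagrangian torus}
\label{sec:review}

We write $T^*T=T\times\R^2$, with symplectic form $\omega=dp\wedge dq$ and projection $\pi$ to $T$. We identify $T$ with the zero section. For $v\in\R^2$, let $v^\perp$ be its rotation by $\pi/2$.

\paragraph{The compactification}
Let $S$ be the round sphere of area $2$, obtained from $[-1,1]\times\R/\Z$ by collapsing each boundary circle to a pole. Let $X=S\times S$, with product symplectic form $\omega$ and complex structure $J_0$. For
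\[
u\in U:=\{\pm(1,0),\pm(0,1)\}
\]
let $D_u\subset X$ be the sphere $\{\langle u,p\rangle=1\}$, and let $D=\bigcup_uD_u$. Then
\[
X\setminus D=\{|p_1|<1,\ |p_2|<1\}\subset T^*T.
\]
Put $A_1=[S\times pt]$ and $A_2=[pt\times S]$. The group $G$ acts on $X$ by rotations of the two factors, and preserves $\omega$, $J_0$ and $D$.

By \cite{ab,kr}, each $L\in\LL(T)$ is a torus, its Maslov class in $T^*T$ vanishes, and $\pi|_L$ is a homotopy equivalence.

\begin{lemma}\label{lem:area}
Let $L\subset X\setminus D$ be a Lagrangian torus whose inclusion is a homotopy equivalence. Then $L$ is exact if and only if
\begin{equation}\label{eqn:area}
\omega(C)=C\cdot D\quad\text{for all }C\in H_2(X,L).
\end{equation}
In that case the Maslov index of $C$ is $2\,C\cdot D$.
\end{lemma}

\begin{proof}
Stokes' theorem gives $\omega(C)=C\cdot D+\int_{\partial C}\lambda$, and $\partial:H_2(X,L)\to H_1(L)$ is onto. The trivialization of $\Lambda^2_{\mathbb C}TX$ over $X\setminus D$ that defines the Maslov class in $T^*T$ is homotopic to the toric section, which vanishes simply along $D$. This gives the last statement.
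\end{proof}

\paragraph{The twist}
Away from the zero section write $p=e^se_\theta$, where $e_\theta=(\cos\theta,\sin\theta)$. Define
\[
\alpha=\langle e_\theta,dq\rangle,\qquad
\beta=\langle e_\theta^\perp,dq\rangle,\qquad
R=\langle e_\theta,\partial_q\rangle,\qquad
V=\langle e_\theta^\perp,\partial_q\rangle .
\]
Then $\omega=e^s(ds\wedge\alpha+d\theta\wedge\beta)$, and $R$ is the Reeb vector field of $\alpha$. Where $\cos\theta>0$, it is a positive multiple of $\partial_{q_1}+\tan\theta\,\partial_{q_2}$, the twist flow of \cite{hs}. Define a $G$-invariant compatible almost complex structure by
\[
\Jc\partial_s=R,\qquad \Jc\partial_\theta=V.
\]

For $u=e_{\theta_u}\in U$, let $T_u$ be the invariant torus $\{\theta=\theta_u\}$. Near it we use the coordinates
\[
s,\qquad t=\langle u,q\rangle,\qquad x=\theta-\theta_u,\qquad y=\langle u^\perp,q\rangle .
\]
The torus $T_u$ is foliated by simple Reeb orbits $\gamma_y$ of class $u$, where $y\in S^1=\R/\Z$. They form a Morse--Bott family. No Reeb orbit is null-homologous in $T^*T$.

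\paragraph{Almost complex structures}
Let $L\in\LL(T)$ lie in $X\setminus D$. A \emph{chart} for $L$ is a symplectic embedding $\psi$ of a neighborhood of $T\subset T^*T$ into $X\setminus D$, such that $\psi(T)=L$ and $\pi\circ\psi|_T$ is homotopic to the identity. Near $L$, the coordinates above always refer to a chart.

An $\omega$-compatible $J$ on $X\setminus L$ is \emph{adapted} if it equals $J_0$ near $D$ and equals $\Jc$ near $L$. This makes $X\setminus L$ a manifold with a negative cylindrical end.

We construct and deform compatible structures through Riemannian metrics, which can be patched, averaged over $G$, and interpolated linearly. Polar decomposition turns a metric into a compatible $J$, smoothly and equivariantly. If a symplectic plane is orthogonal to its $\omega$-complement for the metric, then it is $J$-invariant.

\paragraph{Rulings}
We use Gromov's theorem \cite{gro}, \cite[\S9.4]{ms}: for every $\omega$-compatible $J$ on $X$, the $J$-holomorphic spheres in classes $A_1$ and $A_2$ form two smooth fibrations of $X$ over spheres. These depend smoothly on $J$, and two spheres from different fibrations meet exactly once, transversely.

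\paragraph{Compactness}
We use the compactness theorem of \cite{behwz}, see also \cite{cm}, in the Morse--Bott case. A sequence of genus zero curves of bounded energy has a subsequence converging to a genus zero holomorphic building. The top level lies in $X\setminus L$ and carries the whole relative class in $H_2(X,L)$. The other levels lie in $\R\times T^3$, except that when the neck is stretched along $L$ there is also a bottom level in $T^*T$. Since there are no null-homologous orbits, each nonconstant component below the top level has at least two ends.

\paragraph{Ends and deformations}
The following facts are in \cite{hwz,bo} and \cite[\S3]{we}. Let $P$ be a finite energy plane in $X\setminus L$ asymptotic to $\gamma_{y_0}\subset T_u$. For $s\ll0$ it is a graph
\begin{equation}\label{eqn:graph}
(x,y)=(0,y_0)+\zeta(s,t),
\end{equation}
where $\zeta$ and its derivatives decay exponentially as $s\to-\infty$.

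If $P$ is embedded, its deformations, with $y_0$ free to vary, are governed by a Fredholm Cauchy--Riemann operator on the normal bundle. This operator acts on sections converging exponentially to a constant multiple of $\partial_y$. A nonzero element of its kernel has isolated positive zeroes. It is asymptotic to a nonzero solution $e^{\kappa s}\xi(t)$ of the equation linearized at the trivial cylinder.

If the operator is surjective, then the nearby planes form a manifold, also when $J$ depends on parameters. In that case $\zeta$ varies smoothly in an exponentially weighted norm, so its derivatives with respect to the parameters decay exponentially as well.

\section{Planes in the complement of an exact torus}
\label{sec:planes}

Fix $L\in\LL(T)$ lying in $X\setminus D$, a chart for $L$, and an adapted $J$. No genericity is assumed.

\subsection{Statement and existence}

\begin{definition}
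A \emph{plane of type $u$} is a finite energy $J$-holomorphic plane $P\subset X\setminus L$ with $P\cdot D_u=1$ and $P\cdot D_{u'}=0$ for $u'\ne u$. Let $\M_u$ be the moduli space of such planes.
\end{definition}

By \eqref{eqn:area}, a plane of type $u$ has area $1$, the least possible, and so it is not multiply covered. It gives a homology in $X\setminus D$ between its asymptotic orbit and a meridian of $D_u$. Thus the orbit has class $u$, and is one of the $\gamma_y\subset T_u$. This defines a map
\[
\operatorname{ev}:\M_u\longrightarrow S^1,\qquad P\longmapsto y.
\]

\begin{theorem}\label{thm:planes}
For each $u\in U$, the map $\operatorname{ev}:\M_u\to S^1$ is a diffeomorphism. The planes of the four types are embedded and pairwise disjoint, and those of each type sweep out an embedded hypersurface. They vary smoothly when $L$, the chart and $J$ do.
\end{theorem}

\begin{lemma}\label{lem:exist}
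Each $\M_u$ is nonempty.
\end{lemma}

\begin{proof}
Stretch the neck along $L$, keeping $J$ fixed outside shrinking neighborhoods of $L$. Take the limit of the spheres in class $A_1$ through a fixed point of $L$. The resulting building has a nonconstant bottom component.

By \eqref{eqn:area}, the nonconstant top components have positive integer areas, which add up to $2$. The building is a tree, and the bottom component has at least two ends. Each branch leaving it through an end contains a top component. Hence there are exactly two top components, each of area $1$. Each has only one end, since a further end would lead to a third top component.

These two planes are not contained in $D$. By \eqref{eqn:area} and positivity of intersections, each meets $D$ once. Comparison with $A_1\cdot D_u$ shows that their types are $\pm(1,0)$. The class $A_2$ gives the other two types.
\end{proof}

\subsection{Calculating intersection numbers}
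\label{sec:intersection}

Let $P,P'$ be planes of any of the four types. Define $P\cdot P'$ to be their intersection number after $\theta$ is increased by a small constant far out on the end of $P'$.

If $P$ and $P'$ have different asymptotic orbits, this perturbation creates no intersections. Then $P\cdot P'\ge0$, with equality only if $P\cap P'=\emptyset$.

Let $\tau$ be the trivialization given by $\partial_s,\partial_\theta$ on the end. The relative Chern number $c_\tau(P)$ is half the Maslov index, so it equals $1$ by Lemma~\ref{lem:area}. The end of $P$ is a single strand and has no writhe. The relative adjunction formula \cite[\S3]{hu} therefore gives
\begin{equation}\label{eqn:adj}
P\cdot P=c_\tau(P)-\chi(P)+2\delta(P)=2\delta(P).
\end{equation}
Here $\delta(P)\ge0$, with equality exactly when $P$ is embedded.

\begin{lemma}\label{lem:square}
Choose $P_u,P_u'\in\M_u$ for each $u\in U$. Then
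\[
\sum_{u,u'\in U}P_u\cdot P'_{u'}=0.
\]
\end{lemma}

\begin{proof}
Make all the ends trivial by a small homotopy far out, and truncate them at the boundary of a small disc bundle around $L$. Inside this disc bundle take the two cylinders
\[
C=\{p_2=q_2=0\}\cup\{p_1=q_1=0\}.
\]
The boundary of $C$ consists of one orbit in each $T_u$. Join these orbits to the ends of the $P_u$ by annuli in the tori $T_u$. This gives a closed cycle, which meets each $D_u$ once and so represents $A_1+A_2$. Do the same with the $P_u'$, using a small translate $C'$ of $C$ in the $q$ directions.

Now rotate $p$ through a small angle on the part of the second cycle near $L$. The annuli then contribute no intersections, and
\[
2=(A_1+A_2)^2=C\cdot C'+\sum_{u,u'}P_u\cdot P'_{u'}.
\]
Each cylinder of $C'$ misses the parallel cylinder of $C$, and meets the other one once, positively. Thus $C\cdot C'=2$. This is twice the area of the square with normals $U$, as in \cite[\S3.2]{hs}.
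\end{proof}

\begin{lemma}\label{lem:embedded}
All the planes are embedded. Two planes with different asymptotic orbits are disjoint.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exist}, any plane can be completed to a choice of four planes $P_u$, and so can any two planes of different types. Take $P_u'=P_u$ in Lemma~\ref{lem:square}. Every term is nonnegative, so every term vanishes. This proves embeddedness by \eqref{eqn:adj}, and disjointness for different types.

Given two planes of the same type $u$ with different orbits, use them as $P_u$ and $P_u'$, and take $P'_{u'}=P_{u'}$ for $u'\neq u$. Again every term is nonnegative, and so vanishes.
\end{proof}

\subsection{The moduli spaces}

\begin{lemma}\label{lem:moduli}
\begin{itemize}
\item[\rm(a)] Every plane is regular, and $\operatorname{ev}:\M_u\to S^1$ is a finite smooth covering. For a smooth family of data over a compact manifold $Z$, the total moduli space is a finite smooth covering of $Z\times S^1$.
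\item[\rm(b)] Distinct planes are disjoint, and each component of $\M_u$ sweeps out an embedded hypersurface.
\item[\rm(c)] Each component of $\M_u$ has degree one over $S^1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $\Jc$-holomorphic equation for a graph \eqref{eqn:graph}, linearized at the trivial cylinder, is
\[
\partial_sx=\partial_ty-x,\qquad \partial_sy=-\partial_tx.
\]
Its solutions $e^{\kappa s}\xi(t)$ with $\xi$ constant are the multiples of $\partial_y$, with $\kappa=0$, and of $e^{-s}\partial_x$, with $\kappa=-1$. All other solutions of this form have $\kappa(\kappa+1)=(2\pi k)^2$ for an integer $k\ge1$. When $\kappa>0$, up to scaling and translation in $t$,
\[
\xi(t)=\Big(\cos2\pi kt,\ \frac{2\pi k}{\kappa}\sin2\pi kt\Big),
\]
which has winding number $k$.

The normal bundle $N$ of $P$ has $c_\tau(N)=c_\tau(P)-\chi(P)=0$. Our asymptotic condition admits one of the two modes of winding number zero and excludes the other, so the Conley--Zehnder term in the index vanishes. The index is therefore $\chi(P)+2c_\tau(N)=1$.

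A nonzero kernel element has $\kappa\ge0$, and hence asymptotic winding number $w\ge0$. The end is negative, so the number of zeroes is $c_\tau(N)-w=-w$. Thus $w=0$. This means that the element vanishes nowhere and converges to a nonzero multiple of $\partial_y$. Consequently the kernel is one-dimensional, the operator is surjective, and $\operatorname{ev}$ is a local diffeomorphism.

For compactness, consider a building which is a limit of planes of type $u$. Its top level has area $1$, and so has a single component. This component has only one end, because a second end could not be capped off in the lower levels. It is therefore a plane of type $u$. The lower levels form a chain of cylinders between orbits of equal action, so they are trivial. Hence $\M_u$ is compact. The same arguments apply with parameters.

(b) Suppose that distinct planes $P,P'$ with the same orbit intersect. The intersection is isolated and positive, so it persists when $P'$ is moved slightly in $\M_u$. By (a) this changes the orbit of $P'$, which contradicts Lemma~\ref{lem:embedded}. The planes of a component thus define an injective map $S^1\times\mathbb C\to X\setminus L$. It is proper by compactness, and it is an immersion because kernel elements have no zeroes.

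(c) Fix $t$ and $s\ll0$, and send each plane of the component to its point $(x,y)$ in \eqref{eqn:graph}. By (b) this is a simple closed curve in $\R\times S^1$. Its projection to $S^1$ is close to $\operatorname{ev}$, so it has the same nonzero degree. A simple closed curve in a cylinder has degree at most one in absolute value.
\end{proof}

\subsection{The local energy inequality}

The next lemma is the inequality of \cite[\S3.4]{hs} in our coordinates.

\begin{lemma}\label{lem:LEI}
Let $C$ be a $\Jc$-holomorphic curve transverse to $\{\theta=\theta_1\}$. Let $\sigma$ be a nonempty union of closed components of the slice $C\cap\{\theta=\theta_1\}$, oriented as the boundary of the side $\theta\le\theta_1$. Then its class $[\sigma]\in H_1(T)=\Z^2$ satisfies
\[
\langle e_{\theta_1}^\perp,[\sigma]\rangle>0.
\]
\end{lemma}

\begin{proof}
A positive tangent vector to $\sigma$ has the form $\Jc n$, where $n$ is tangent to $C$ and $d\theta(n)>0$. Since $\beta\circ\Jc=d\theta$, the form $\beta$ is positive on $\sigma$. Its integral over $\sigma$ is $\langle e_{\theta_1}^\perp,[\sigma]\rangle$.
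\end{proof}

\begin{corollary}\label{cor:cross}
The end of a plane of type $u$ meets the hypersurface $\{\theta=\theta_u\}$ at arbitrarily negative values of $s$.
\end{corollary}

\begin{proof}
Suppose that $x=\theta-\theta_u$ does not vanish on the part $s\le s_0$ of the end. We may assume that $J=\Jc$ there. Recall that $x\to0$ as $s\to-\infty$.

If $x>0$, choose a regular value $x_1>0$ which is small, and in particular is below the minimum of $x$ on the circle $s=s_0$. The slice $\sigma=\{x=x_1\}$ of the end is compact. It bounds the region $\{x\le x_1\}$, which contains a neighborhood of the puncture and misses the circle $s=s_0$. So $[\sigma]=u$. But
\[
\langle e^\perp_{\theta_u+x_1},u\rangle=-\sin x_1<0,
\]
contrary to Lemma~\ref{lem:LEI}. If $x<0$, the same argument with $x_1<0$ gives $[\sigma]=-u$, and the pairing is $\sin x_1<0$.
\end{proof}

\subsection{Straightening and uniqueness}
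\label{sec:unique}

Fix a smooth function $\rho:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Consider a component of $\M_u$. By Lemma~\ref{lem:moduli}(c) its planes are labelled by $y\in S^1$. We \emph{straighten} them at level $s_1$ by replacing $\zeta$ with $\rho(s-s_1)\zeta$ in \eqref{eqn:graph}.

\begin{lemma}\label{lem:straight}
If $s_1\ll0$, the straightened planes are symplectic and foliate an embedded hypersurface. They are unchanged for $s\ge s_1+1$, and they are the trivial half-cylinders over the orbits $\gamma_y$ for $s\le s_1$. In a compact family, $s_1$ can be chosen uniformly.
\end{lemma}

\begin{proof}
By compactness, for $s_1\ll0$ the planes meet $\{s\le s_1+1\}$ only in the graphs \eqref{eqn:graph}. On this region $\rho(s-s_1)\zeta$ is arbitrarily $C^1$-small as a function of $(y,s,t)$. The modified hypersurface is thus $C^1$-close to $\{x=0\}$ there, and its leaves are $C^1$-close to trivial cylinders. Translation in $s$ only rescales $\omega$, so the leaves are symplectic.
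\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
By Lemmas~\ref{lem:exist}, \ref{lem:embedded} and \ref{lem:moduli}, it remains to show that the covering $\operatorname{ev}$ has degree one.

Straighten one component of $\M_u$, and let $H$ be the resulting hypersurface. Modify $J$ near $\{s_1\le s\le s_1+1\}$ to an adapted $J^*$ for which the leaves of $H$ are holomorphic. These leaves form a component of the moduli space for $J^*$.

Any other $J^*$-holomorphic plane of type $u$ would be disjoint from $H$, by Lemma~\ref{lem:moduli}(b). But $H$ contains $\{\theta=\theta_u,\ s\le s_1\}$, so this is impossible by Corollary~\ref{cor:cross}. Thus the degree for $J^*$ is one. Join $J$ to $J^*$ by a path of adapted structures. By Lemma~\ref{lem:moduli}(a), the degree is constant along the path.
\end{proof}

\section{Contracting a family of Lagrangians}
\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Let $Z$ be a sphere of any dimension, and let $z\mapsto L_z$ be a map $Z\to\LL^G$. We must show that it is homotopic to the constant map with value $T$.

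After a homotopy we may assume that the family is smooth. After rescaling $p$ we may assume that each $L_z$ lies in $X\setminus D$. Every object below depends smoothly on $z$.

\subsection{Charts}

Give $L_z$ the metric induced by the flat metric on $T\times\R^2$. There is a unique function $\xi_z:L_z\to\R^2$ of mean zero such that
\[
h_z=\pi+\xi_z:L_z\longrightarrow T
\]
pulls back $dq_1$ and $dq_2$ to harmonic forms. By uniqueness, $h_z$ is $G$-equivariant.

A nonzero harmonic $1$-form on a torus has no zeroes. Hence $h_z$ is a local diffeomorphism. It is homotopic to the homotopy equivalence $\pi|_{L_z}$, so it is a diffeomorphism.

Weinstein's construction, performed with an invariant metric, extends $h_z^{-1}$ to an equivariant chart $\psi_z$. Choose $G$-invariant adapted structures $J_z$ on $X\setminus L_z$, equal to $\Jc$ on a punctured disc bundle whose radius is independent of $z$.

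\subsection{Making the Lagrangians into products}

\begin{proposition}\label{prop:product}
There are $G$-invariant compatible structures $J_z'$ on $X$, equal to $J_0$ near $D$, with the following property. For $i=1,2$ there is a smooth embedded circle $F_i(y)$, $y\in S^1$, in the space of $J_z'$-holomorphic spheres of class $A_i$, such that $L_z$ consists of the points $F_1(y)\cap F_2(y')$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:planes} to $J_z$. An element $g\in G$ sends a plane of type $u$ to a plane of type $gu$. By uniqueness, $G$ preserves the collection formed by the four circles of planes.

Straighten all the planes at a common level $s_1\ll0$. The group preserves $s$ and acts on the coordinates $t,x,y$ by signs and translations, so straightening commutes with $G$. The four straightened hypersurfaces are still disjoint, since near $L_z$ they are close to different values of $\theta$.

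Near $L_z$, the straightened planes of types $\pm(1,0)$ are the two halves of the cylinders $\{p_2=0,\ q_2=y\}$. They join across $L_z$ to form embedded symplectic spheres $F_1(y)$. These have class $A_1$, by their intersection numbers with the $D_u$. In the same way we get spheres $F_2(y')$ of class $A_2$, which near $L_z$ are the cylinders $\{p_1=0,\ q_1=y'\}$.

The two families sweep out embedded hypersurfaces $H_1,H_2$ with $H_1\cap H_2=L_z$. The sphere $F_1(y)$ meets $F_2(y')$ at the point of $L_z$ with coordinates $(q_1,q_2)=(y',y)$.

Near $L_z$ all these spheres are holomorphic for the structure $\partial_{p_i}\mapsto\partial_{q_i}$ of the chart. Near $D$ they are holomorphic for $J_0$. Elsewhere $H_1$ and $H_2$ are disjoint. We can therefore choose an invariant metric which agrees with the metrics of these two structures near $L_z$ and $D$, and for which the tangent planes of the spheres are orthogonal to their $\omega$-complements. Polar decomposition gives $J_z'$.
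\end{proof}

\begin{proposition}\label{prop:coordinates}
For $r\in[0,1]$ there are $G$-invariant compatible structures $J_{z,r}$ on $X$, equal to $J_0$ near $D$, and $G$-equivariant diffeomorphisms $\Phi_{z,r}$ of $X$, such that:
\begin{itemize}
\item[\rm(a)] $\Phi_{z,r}$ preserves each $D_u$;
\item[\rm(b)] $\Phi_{z,0}=\mathrm{id}$ and $\Phi_{z,1}(L_z)=T$;
\item[\rm(c)] $\Phi_{z,r}^*\omega$ tames $J_{z,r}$.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in three steps.

\medskip\noindent{\bf Step 1.}
Interpolate metrics to join $J_{z,0}=J_0$ to $J_{z,1}=J_z'$. Let $B_1$ be the space of $J_{z,r}$-holomorphic spheres in class $A_2$, and $B_2$ the space of those in class $A_1$. By Gromov's theorem the natural map $X\to B_1\times B_2$ is a diffeomorphism.

Each $B_i$ carries a $G$-action and two marked points, given by components of $D$. As $(z,r)$ varies, the $B_i$ form a bundle over $Z\times[0,1]$. Choose a lift of $\partial_r$ tangent to the marked sections, and average it over $G$. Its flow identifies $B_i$ equivariantly with its value $S$ at $r=0$, sending the marked points to the poles.

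We obtain equivariant diffeomorphisms $\Phi^0_{z,r}:X\to S\times S$. They satisfy (a), equal the identity at $r=0$, and carry the rulings of $J_{z,r}$ to the standard rulings. By Proposition~\ref{prop:product},
\[
\Phi^0_{z,1}(L_z)=\ell_{1,z}\times\ell_{2,z},
\]
where each $\ell_{i,z}$ is a $G$-invariant embedded circle in the annulus $(-1,1)\times\R/\Z$. These circles are essential, because $L_z\to X\setminus D$ is a homotopy equivalence.

\medskip\noindent{\bf Step 2.}
We isotope the circles equivariantly to the equator. Apply curve shortening in the flat cylinder $\R\times\R/\Z$. This flow commutes with $G$, and by the maximum principle it keeps each circle inside the annulus.

By Grayson's theorem \cite{gra}, the flow of an essential embedded circle exists for all time, stays embedded, and has curvature tending to zero. So each circle eventually becomes a graph $p=f(q)$. This condition is open and is preserved by the flow. Since $Z$ is compact, all the circles are graphs after a common finite time. Then scale $f$ linearly to zero, which again commutes with $G$.

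Extend these isotopies to equivariant, compactly supported isotopies $f_{i,z,r}$ of the two annuli. Then
\[
\Phi_{z,r}=(f_{1,z,r}\times f_{2,z,r})\circ\Phi^0_{z,r}
\]
satisfies (a) and (b), and still carries rulings to rulings.

\medskip\noindent{\bf Step 3.}
The form $\Phi_{z,r}^*\omega$ is a sum $\eta_1+\eta_2$, where $\eta_i$ is the pullback of an area form on $B_i$. The kernel of $\eta_i$ is $J_{z,r}$-invariant. Hence $\eta_i(v,J_{z,r}v)$ has constant nonzero sign for $v$ outside this kernel. The sign is positive at $r=0$, and so for all $r$. The two kernels are transverse, and (c) follows.
\end{proof}

\subsection{Interpolating the symplectic forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $a\in[0,1]$ set
\[
\omega_{z,r,a}=(1-a)\,\Phi_{z,r}^*\omega+a\,\omega .
\]
These forms are $G$-invariant and cohomologous. They all tame $J_{z,r}$, so they are symplectic, and the $D_u$ are symplectic for them. By Proposition~\ref{prop:coordinates}(a), the components of $D$ meet orthogonally for $\Phi_{z,r}^*\omega$, and hence for every $\omega_{z,r,a}$.

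Lemma~\ref{lem:moser} gives equivariant diffeomorphisms $\Psi_{z,r,a}$ preserving each $D_u$, such that
\[
\Psi_{z,r,a}^*\,\omega_{z,r,a}=\Phi_{z,r}^*\omega,\qquad
\Psi_{z,r,0}=\Psi_{z,0,a}=\mathrm{id}.
\]
We concatenate two homotopies.

The first is
\[
r\longmapsto\Psi_{z,r,1}\circ\Phi_{z,r}^{-1}(T).
\]
Here $\Psi_{z,r,1}\circ\Phi_{z,r}^{-1}$ is an equivariant symplectomorphism of $(X,\omega)$ preserving each $D_u$. By Lemma~\ref{lem:area}, the image of $T$ is an exact Lagrangian in $X\setminus D$, and so lies in $\LL^G$. This homotopy runs from $T$ to $\Psi_{z,1,1}(L_z)$.

The second is
\[
a\longmapsto\Psi_{z,1,1}\circ\Psi_{z,1,a}^{-1}(L_z).
\]
The torus $L_z$ is Lagrangian and satisfies \eqref{eqn:area} for $\omega$. The same holds for $\Phi_{z,1}^*\omega$, because $\Phi_{z,1}(L_z)=T$. So it holds for each $\omega_{z,1,a}$. The map $\Psi_{z,1,1}\circ\Psi_{z,1,a}^{-1}$ is an equivariant symplectomorphism from $\omega_{z,1,a}$ to $\omega$ preserving each $D_u$. Thus this homotopy also lies in $\LL^G$. It runs from $\Psi_{z,1,1}(L_z)$ to $L_z$.

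Together they join the constant family $T$ to the family $L_z$.
\end{proof}

\section{The torus and the Klein bottle}
\label{sec:consequences}

\subsection{Exact Lagrangians}

\begin{proof}[Proof of Theorems~\ref{thm:klein} and \ref{thm:strong}]
For the torus, take $G$ trivial in Theorem~\ref{thm:main}.

For the Klein bottle, let $G$ be generated by $(q_1,q_2)\mapsto(-q_1,q_2+\frac12)$, so that $T^*K=T^*T/G$. Every $L\in\LL(K)$ surjects onto $\pi_1(K)$ by \cite{ab,kr}. Its preimage in $T^*T$ is therefore connected, and lies in $\LL^G$. Conversely, the quotient of an element of $\LL^G$ is exact, since real cohomology injects under a finite cover.

Thus $\LL(K)$ is homeomorphic to $\LL^G$, and is weakly contractible. In particular it is connected, which is Theorem~\ref{thm:klein}.
\end{proof}

\subsection{Arbitrary Klein bottles}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Let $L\subset T^*K$ be a Lagrangian Klein bottle. The real locus of the blowup of $\mathbb CP^2$ at a real point is a Lagrangian copy of $K$. After rescaling, $L$ lies in a Weinstein neighborhood of this copy.

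By Shevchishin \cite{sh} and Nemirovski \cite{ne}, a Lagrangian Klein bottle in a closed symplectic $4$-manifold with $c_1\cdot[\omega]>0$ is nonzero in mod $2$ homology. Hence the projection $L\to K$ has nonzero degree mod $2$. It cannot factor through a noncompact cover, so the image of $\pi_1(L)$ has finite index.

It follows that $H^1(K;\R)\to H^1(L;\R)$ is injective. Both spaces are one-dimensional, so it is an isomorphism. There is thus a unique $c$ for which the translate of $L$ by $-c\,dq_2$ is exact. Apply Theorem~\ref{thm:klein} to this translate. The class $[\lambda|_L]$ is preserved by Hamiltonian isotopies, which gives the uniqueness of $c$.
\end{proof}

\subsection{The general case}
\label{sec:general}

We have used flatness twice. It gives the compactification $X$, with its two rulings. It also makes the orbits in a given class form a circle, so that $\operatorname{ev}$ is a covering map. On a surface of negative Euler characteristic, parallel geodesics in a flat collar form only an interval, and the end of a curve may leave that interval. We do not know how to prevent this, and we prove nothing about the conjecture for such surfaces.

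\appendix
\section{An argument from Moser theory}

\begin{lemma}\label{lem:moser}
Let $\omega_a$, $a\in[0,1]$, be a smooth family of cohomologous $G$-invariant symplectic forms on $X$. Suppose that for each $a$ the spheres $D_u$ are symplectic and meet orthogonally. Then there is a $G$-equivariant isotopy $\Psi_a$, preserving each $D_u$, with $\Psi_0=\mathrm{id}$ and $\Psi_a^*\omega_a=\omega_0$. It depends smoothly on any further parameters, and it is the identity when the family is constant.
\end{lemma}

\begin{proof}
Fix $a$. Let $N_u$ be the $\omega_a$-complement of $TD_u$ along $D_u$. It suffices to find an invariant primitive of $\dot\omega_a$ which vanishes on each $N_u$, for then Moser's vector field is tangent to each $D_u$. The construction below is smooth in all parameters and linear in $\dot\omega_a$.

Start with the primitive $\nu$ given by Hodge theory for a fixed metric. Subtract the differentials of cut-off linear functions so that $\nu$ vanishes at the four double points of $D$. We look for a function $g$ with
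\begin{equation}\label{eqn:g}
g|_D=0,\qquad dg|_{N_u}=\nu|_{N_u}.
\end{equation}
Local solutions can be patched by a partition of unity, because they vanish on $D$. Near a smooth point of $D$ we take $g$ linear in the normal coordinate.

Near a double point, use coordinates $(v,w)\in\R^2\times\R^2$ in which the two branches are $\{w=0\}$ and $\{v=0\}$. Their complements consist of the vectors $(n(v)w',w')$ and $(v',m(w)v')$ respectively. By orthogonality $n(0)=m(0)=0$. Define
\[
E(v)w'=\nu_{(v,0)}(n(v)w',w'),\qquad
F(w)v'=\nu_{(0,w)}(v',m(w)v').
\]
Then $E(0)=F(0)=0$. Moreover
\[
(dE_0v')w'-(dF_0w')v'=d\nu\big((v',0),(0,w')\big)=0,
\]
since the branches are orthogonal for all the forms $\omega_a$, and hence for $\dot\omega_a$. It follows that
\[
g(v,w)=E(v)w+F(w)v-(dE_0v)w
\]
satisfies \eqref{eqn:g} on both branches.

The average of $\nu-dg$ over $G$ is the required primitive.
\end{proof}

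\begin{thebibliography}{99}

\bibitem{ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem{abh} N. Adaloglou, G. Bargall\'o i G\'omez, J. Hauber, \emph{The nearby Lagrangian conjecture for pinwheels}, arXiv:2605.22473.

\bibitem{bo} F. Bourgeois, \emph{A Morse--Bott approach to contact homology}, Ph.D. thesis, Stanford University (2002).

\bibitem{behwz} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem{cm} K. Cieliebak, K. Mohnke, \emph{Compactness for punctured holomorphic curves}, J. Symplectic Geom. 3 (2005).

\bibitem{cs} K. Cieliebak, M. Schwingenheuer, \emph{Hamiltonian unknottedness of certain monotone Lagrangian tori in $S^2\times S^2$}, Pacific J. Math. 299 (2019).

\bibitem{dgi} G. Dimitroglou Rizell, E. Goodman, A. Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$}, Geom. Funct. Anal. 26 (2016).

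\bibitem{gra} M. Grayson, \emph{Shortening embedded curves}, Ann. of Math. 129 (1989).

\bibitem{gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{hi} R. Hind, \emph{Lagrangian spheres in $S^2\times S^2$}, Geom. Funct. Anal. 14 (2004).

\bibitem{hpw} R. Hind, M. Pinsonnault, W. Wu, \emph{Symplectomorphism groups of non-compact manifolds, orbifold balls, and a space of Lagrangians}, J. Symplectic Geom. 14 (2016).

\bibitem{hwz} H. Hofer, K. Wysocki, E. Zehnder, \emph{Properties of pseudoholomorphic curves in symplectisations IV: Asymptotics with degeneracies}, in: Contact and symplectic geometry, Cambridge Univ. Press (1996).

\bibitem{hu} M. Hutchings, \emph{An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. 4 (2002).

\bibitem{hs} M. Hutchings, M. Sullivan, \emph{The periodic Floer homology of a Dehn twist}, Algebr. Geom. Topol. 5 (2005), 301--354.

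\bibitem{kr} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M. Abouzaid, Geom. Topol. 17 (2013).

\bibitem{lw} T.-J. Li, W. Wu, \emph{Lagrangian spheres, symplectic surfaces and the symplectic mapping class group}, Geom. Topol. 16 (2012).

\bibitem{ms} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc. (2012).

\bibitem{ne} S. Nemirovski, \emph{Homology class of a Lagrangian Klein bottle}, Izv. Math. 73 (2009).

\bibitem{oa} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint (September 2026), github.com/openai/math.

\bibitem{sh} V. Shevchishin, \emph{Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups}, Izv. Math. 73 (2009).

\bibitem{we} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010).

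\bibitem{we2} C. Wendl, \emph{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. 151 (2010).

\end{thebibliography}

\end{document}
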